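\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title{The length representation and the\\ Andersen--Masbaum--Ueno conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantum representations of mapping class groups in bases
where geodesic length operators are diagonal. The conjecture of Andersen,
Masbaum and Ueno is proved for all point-pushing maps of all surfaces, and
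for all mapping classes of spheres with at most eight holes.
\end{abstract}

\tableofcontents

\part{Introduction}

The $SU(2)$ theory of Witten, Reshetikhin and Turaev, in the form given to
it in \cite{BHMV}, provides for each integer $r\geq 3$ an assignment
\[
(\Sigma,k)\;\longrightarrow\;\big(\,V_r(\Sigma,k)\,,\,\rho_r\,\big),
\qquad\text{where}
\]
\begin{itemize}
\item[(i)] $\Sigma$ is a closed oriented surface with framed marked points,
which may equally be regarded as holes,
\item[(ii)] $k$ gives each marked point a colour in $\{0,\dots,r-2\}$,
\item[(iii)] $V_r(\Sigma,k)$ is a finite-dimensional vector space,
\item[(iv)] $\rho_r$ is a projective representation of the pure mapping
class group on $V_r(\Sigma,k)$, depending on a primitive $4r$-th root of
unity $A$.
\end{itemize}
A multitwist, that is, a product of powers of Dehn twists along disjoint
curves, has finite order in every $\rho_r$.

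\section{Motivation}

The other mapping classes of infinite order are expected to behave quite
differently.

\begin{conj}[\cite{AMU}]\label{amu}
Let $f$ be a mapping class with a pseudo-Anosov piece. For every
sufficiently large $r$ there is a colouring for which $\rho_r(f)$ has
infinite order.
\end{conj}

The conjecture was proved for the four-holed sphere in \cite{AMU} and for
the one-holed torus in \cite{S1}. To our knowledge these are the only
surfaces with pseudo-Anosov classes for which it was known in full.
On other surfaces it is known for special families. These include braids
whose stretch factor is visible in the homology of a cyclic cover
\cite{EJ,S2}, and monodromies of fibered manifolds whose Turaev--Viro
invariants grow exponentially \cite{DK}. The derived subgroup of the Johnson
kernel was recently treated in \cite{De}.

A case of particular interest is obtained by pushing a marked point along a
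loop $\gamma$. The resulting class has a pseudo-Anosov piece precisely if
$\gamma$ is not a power of a simple loop, and it is pseudo-Anosov if
$\gamma$ fills the surface \cite{Kr}. Conjecture \ref{amu} then says that the
quantum representations of surface groups recognize the simple loops.
Koberda and Santharoubane verified this for a figure eight \cite{KS}.
March\'e and Santharoubane singled out this case of the conjecture, showed
that the normalized traces converge to Laurent polynomials, and deduced it
for the loops which they call Euler-incompressible \cite{MS}.

\section{Aims}

We are going to prove the following two statements.
\begin{itemize}
\item[(A)] Conjecture \ref{amu} holds for every point-pushing map of every
surface. On a closed surface the spectral radius is bounded below in terms
of the minimal hyperbolic length of the loop (Theorem \ref{thmA} and
Corollary \ref{corA}).
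\item[(B)] Conjecture \ref{amu} holds for every mapping class of a sphere
with at most eight holes, with a colouring independent of $r$
(Theorem \ref{thmB}).
\end{itemize}

The method is suggested by Teschner's work on quantum Teichm\"uller theory
\cite{Te}. There one starts from the explicit formulae attached to a
triangulation and carries them over to a pants decomposition. In the
resulting \emph{length representation} the length operators are diagonal,
a Dehn twist is a Gaussian function of a length, and the change of
representation is assembled from contributions of single three-holed
spheres (trinions). The spaces $V_r$ have had bases of this kind from the
outset. What we take from \cite{Te} is the strategy of transporting
information into them one trinion at a time.

For (A) the information is the positivity of length functions in shear
coordinates. We carry it over to Fenchel--Nielsen coordinates, and show that
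it prevents cancellations in one particular value of the polynomials of
\cite{MS}.

For (B) we compare the Gaussian form of the twists with locality. A
counterexample would have the spectrum of a multitwist. Since quadratic
forms in few variables prefer some residues to others, it would have very
large eigenspaces at suitable levels. On the other hand, a point which moves
from trinion to trinion acts by a network of $2\times2$ matrices, and the
eigenspaces of such a network are small.

\section{Overview}

Part II is classical. Its result is Proposition \ref{growth}, which expresses
the minimal length of a closed curve through the constant terms of the
powers of its trace.

Part III contains two calculations in the length representation. In
\S\ref{traces} we relate the traces of $\rho_r$ to these constant terms, and
in \S\ref{network} we bound the eigenspaces of a moving point.

The statements (A) and (B) are derived in Part IV. Two elementary lemmas are
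proved in the appendices.

\section{Outlook}

Conjecture \ref{amu} is not settled here in general. Our arguments need a
marked point and say nothing about closed unmarked surfaces. The number
eight comes from Lemma \ref{quad}, which concerns quadratic forms in at most
four variables. Remark \ref{moreholes} says what remains true with more
holes. We also do not address the further prediction of \cite{AMU} that the
representations determine the stretch factor.

\part{Length functions on Teichm\"uller space}

In this part $\Sigma$ is a closed surface of genus $g\geq2$ without marked
points, and $\CT$ is its Teichm\"uller space.

\section{Bracelets}

For a free homotopy class $\gamma$ with geodesic length function
$\ell_\gamma$ let
\[
t_\gamma=2\cosh(\ell_\gamma/2),\qquad
\ell_{\min}(\gamma)=\inf_{\CT}\ell_\gamma .
\]
Let $\CF$ be the real algebra of functions on $\CT$ generated by the
$t_\gamma$. A multicurve $\lambda=\sum_j n_jc_j$ consists of disjoint,
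essential, pairwise non-isotopic simple closed curves $c_j$ with weights
$n_j\geq1$. Its \emph{bracelet} is
\[
B_\lambda=\prod_j t_{c_j^{n_j}},\qquad B_\emptyset=1 .
\]
The bracelets form a basis of $\CF$. Indeed, the multicurves give a basis of
the regular functions on the character variety \cite{CM}, and $\CT$ is
Zariski dense. We will use the following result of D.~Thurston.

\begin{thm}[\cite{Th}]\label{thurston}
Every product of functions $t_\gamma$, where the curves $\gamma$ need not be
simple, is a linear combination of bracelets with non-negative integer
coefficients.
\end{thm}

\begin{defn}
For $F\in\CF$ let $\epsilon(F)$ be the coefficient of $B_\emptyset$ in $F$.
\end{defn}

\section{From triangulations to pants decompositions}

Fix a pants decomposition $\CP$, whose curves will be called cuffs. Let
\[
Q_c=e^{-\ell_c/2},\qquad w_c=(1-Q_c^2)^{-1}\qquad(c\in\CP).
\]
The following is a form of the shear coordinates along a finite lamination
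\cite{Bo}, written with the matrices of \cite{Fo}.

\begin{propn}\label{positive}
There are functions $E_c$ on $\CT$, $c\in\CP$, with the following properties.
\begin{itemize}
\item[(i)] The map $(Q,E):\CT\to(0,1)^{\CP}\times(0,\infty)^{\CP}$ is a
bijection.
\item[(ii)] Each $t_\gamma$ is a polynomial with non-negative coefficients in
the $Q_c^{\pm1/2}$, $E_c^{\pm1}$ and $w_c$.
\end{itemize}
\end{propn}

\begin{proof}
Cut each trinion into two ideal triangles by three geodesic leaves, one for
each pair of its boundary components. Let the leaves spiral in such a way
that a path heading towards a cuff has their common ideal endpoint on its
left.

The group $PSL_2(\BR)$ acts simply transitively on the unit tangent vectors
of the hyperbolic plane, and we record a move from one vector to another by
right multiplication. To a transversely oriented side of an ideal triangle
we attach the normal vector at its point of contact with the inscribed
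circle. Let
\[
{\rm L}=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
{\rm H}(Z)=\begin{pmatrix}Z&0\\0&Z^{-1}\end{pmatrix}.
\]
A left turn in a triangle is the move ${\rm L}$, and a right turn is
${\rm L}^t$. The passage across the leaf between boundary components $i$ and
$j$ is ${\rm H}(Z_{ij})$ for some $Z_{ij}>0$. Reversing a path transposes its
matrix.

One full turn around the boundary component $1$ is
\[
C={\rm H}(Z_{12})\,{\rm L}\,{\rm H}(Z_{13})\,{\rm L}
=\begin{pmatrix}Z_{12}Z_{13}&y\\0&(Z_{12}Z_{13})^{-1}\end{pmatrix},
\]
where $y$ is a Laurent polynomial in the $Z_{ij}$ with positive coefficients.
The leaves accumulate on the cuff, so that $Z_{12}Z_{13}=Q_1$. By symmetry
$Z_{12}=(Q_1Q_2/Q_3)^{1/2}$, and similarly for the other leaves. Moreover
\begin{equation}\label{limitframe}
\lim_{N\to\infty}C^N\,{\rm H}(Q_1)^{-N}=
\begin{pmatrix}1&Q_1yw_1\\0&1\end{pmatrix}.
\end{equation}
This move ends at a vector normal to the axis of $C$, which is a lift of the
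cuff. Starting one full turn later changes the end by ${\rm H}(Q_1)$.

Each side of a cuff $c$ thus determines a point of $c$. Let
${\rm H}(E_c)$ be the translation between lifts of these two points, chosen
continuously over $\CT$. A twist by the distance $s$ along $c$ multiplies
$E_c$ by $e^{\pm s/2}$ and does not affect the other $E_{c'}$. So the $E_c$
are exponentials of Fenchel--Nielsen twist parameters, which gives (i).

Part (ii) is clear for the trivial class and for powers of a cuff. Every
other closed geodesic is transverse to the leaves and the cuffs. By
\eqref{limitframe}, a crossing of $c$, together with the two infinite
sequences of turns next to it, contributes
\[
\begin{pmatrix}1&Q_cyw_c\\0&1\end{pmatrix}{\rm H}(E_cQ_c^{\,j})
\begin{pmatrix}1&0\\Q_cy'w_c&1\end{pmatrix},\qquad j\in\BZ .
\]
The holonomy is a finite product of such matrices and of matrices ${\rm L}$,
${\rm L}^t$, ${\rm H}(Z_{ij})$. Its trace is positive, and therefore equal to
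$t_\gamma$.
\end{proof}

\section{The growth of constant terms}

By expanding the $w_c$ we may write each $F\in\CF$ as a convergent Laurent
series in the $Q_c^{1/2}$ and $E_c$. The series is unique by Proposition
\ref{positive}(i). Let us call a monomial \emph{dominant} if it has the form
$\prod_cQ_c^{-\nu_c}$ with all $\nu_c\geq0$. Let $\Dom(F)$ be the sum of the
coefficients of the dominant monomials in $F$. This is a finite sum, and it
is linear in $F$.

Dominant monomials are at least $1$ on $\CT$. If the series of $F$ has
non-negative coefficients, it follows that $\Dom(F)\leq\inf_\CT F$. By
pinching the components of $\lambda$ we find in particular
\begin{equation}\label{dombound}
\Dom(B_\lambda)\leq 2^{3g-3}.
\end{equation}
For high powers there is a converse inequality.

\begin{lem}\label{cramer}
Let $F$ be a polynomial with non-negative coefficients in the
$Q_c^{\pm1/2}$, $E_c^{\pm1}$ and $w_c$. Then
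$\limsup_N\Dom(F^N)^{1/N}\geq\inf_\CT F$.
\end{lem}

The proof is given in Appendix \ref{appA}.

\begin{propn}\label{growth}
For every closed curve $\gamma$ we have
\[
\limsup_{N\to\infty}\,\epsilon\big(t_\gamma^N\big)^{1/N}
=2\cosh\big(\ell_{\min}(\gamma)/2\big).
\]
\end{propn}

\begin{proof}
Write $t_\gamma^N=\sum_\lambda a_\lambda B_\lambda$. The $a_\lambda$ are
non-negative integers by Theorem \ref{thurston}. Hence
$\epsilon(t_\gamma^N)\leq t_\gamma^N$ at every point of $\CT$, which gives
the upper bound.

Evaluation at one fixed point of $\CT$ also shows that the multicurves with
$a_\lambda\neq0$ have length $O(N)$. Their number $M_N$ is therefore bounded
by a polynomial in $N$. We have $\epsilon(B_\lambda B_\mu)\geq0$ by Theorem
\ref{thurston}, and $\epsilon(B_\lambda^2)\geq1$ because
$t_{c^n}^2=t_{c^{2n}}+2$. Together with \eqref{dombound} this yields
\[
\epsilon\big(t_\gamma^{2N}\big)\;\geq\;\sum_\lambda a_\lambda^2\;\geq\;
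\frac1{M_N}\Big(\sum_\lambda a_\lambda\Big)^2\;\geq\;
\frac{\Dom(t_\gamma^N)^2}{4^{3g-3}M_N}\,.
\]
The lower bound now follows from Proposition \ref{positive} and Lemma
\ref{cramer}.
\end{proof}

\part{The length representation at level $r$}

\section{Conventions}\label{conventions}

We will need the following standard properties \cite{BHMV}.
\begin{itemize}
\item[(i)] A pants decomposition determines a basis of $V_r(\Sigma,k)$,
labelled by the admissible colourings of the cuffs. Admissibility means that
the colours $a,b,c$ around each trinion satisfy the triangle inequalities,
and that $a+b+c$ is even and at most $2r-4$. The Dehn twist along a cuff of
colour $a$ has the eigenvalue
\begin{equation}\label{gauss}
\mu_a=(-A)^{a(a+2)} .
\end{equation}
\item[(ii)] Cutting along a curve decomposes $V_r$ as a direct sum over the
colour of that curve. This is compatible with mapping classes and with
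motions of marked points which are supported away from the curve.
\item[(iii)] The representations for different $A$ are Galois conjugate. The
one for $A=e^{\pi i/2r}$ is unitary.
\item[(iv)] A framed braid $\beta$ in $\Sigma\times[0,1]$ defines an operator
on $V_r(\Sigma,k)$, which represents the corresponding mapping class. Its
trace is the invariant $Z_r(\hat\beta)$ of the closed braid in
$\Sigma\times S^1$. The invariant $Z_r$ satisfies the Kauffman skein
relations. A component of colour $k$ stands for its threading by the
Chebyshev polynomial $S_k$ of the second kind.
\end{itemize}
The determinant of the operator of a pure braid is a root of unity, since it
is a product of twists. If this operator has an eigenvalue of modulus greater
than one for some $A$, it therefore has infinite projective order for all $A$.

Let $c$ be a simple closed curve. The skein module of the thickened torus
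$c\times S^1\times[0,1]$ is spanned by the empty link and the elements
$(m,j)_T$ of Frohman and Gelca \cite{FG}. Here $m$ counts the turns along $c$
and $j$ those along $S^1$, and $(m,j)_T$ is a primitive curve threaded by a
Chebyshev polynomial of the first kind. Let $e_a\in V_r(c\times S^1)$ be the
vector given by a fibre $\{{\rm pt}\}\times S^1$ of colour $a$ in a solid
torus with meridian $c$. For a suitable orientation of the torus one has
\cite{FG,GU}
\begin{equation}\label{torus}
(m,j)_T\;e_a=(-1)^mA^{\pm mj}\big(A^{2m(a+1)}e_{a+j}+A^{-2m(a+1)}e_{a-j}\big).
\end{equation}
Indices out of range are interpreted by odd reflection at $-1$ and $r-1$.

\section{Traces for large level}\label{traces}

Let $\Sigma$ be closed of genus $g\geq2$, and let $d_r$ be the dimension of
$V_r(\Sigma)$ without marked points. It is of order $r^{3g-3}$.

Lift the Fuchsian representations continuously to $SL_2(\BR)$, and extend
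each lift $\varrho$ to $\pi_1(\Sigma\times S^1)$ by sending the fibre to $-1$.
To a link with components $K_i$ we associate
\[
\ev\Big(\bigcup_iK_i\Big)=\prod_i\big(-\tr\varrho(K_i)\big)\;\in\;\CF .
\]
This respects the skein relations at $A=-1$ \cite{Bul}, and we extend it to
skein elements by setting $A=-1$ in the coefficients.

Part (i) of the next proposition is due to March\'e and Santharoubane
\cite{MS}. We include a proof because it also gives part (ii), on which our
application rests.

\begin{propn}\label{limit}
Let $L$ be a $\BZ[A^{\pm1}]$-linear combination of framed links in
$\Sigma\times S^1$, each of which meets $\Sigma\times\{1\}$ in an even number
of points. There is a Laurent polynomial $P_L$ with the following properties.
\begin{itemize}
\item[(i)] Let the primitive $4r$-th roots of unity $A_r$ converge to $u$,
where $u$ is not a root of unity. Then $Z_r(L)/d_r\to P_L(u)$.
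\item[(ii)] $P_L(-1)=\epsilon(\ev L)$.
\end{itemize}
\end{propn}

\begin{proof}
Project a link generically to $\Sigma$. Over a double point the two strands
can be brought together along the fibre, and the crossing can then be
resolved. We may therefore assume that the projection is embedded. The link
then lies over a disjoint union of discs and of essential, pairwise
non-parallel annuli. The skein module of a solid torus is spanned by parallel
copies of its core, and $(0,j)_T$ is a polynomial in the fibre. Consequently
\[
L=\sum_{t\ \rm even}p_t(A)\,z^t+\sum_K p_K(A)\,K,\qquad p_t,p_K\in\BZ[A^{\pm1}].
\]
Here $z^t$ is a union of $t$ fibres. Each $K$ consists of some fibres together
with elements $(m_i,j_i)_T$, $m_i\neq0$, over a non-empty collection of
disjoint, essential, non-parallel curves $c_i$. Only even $t$ occur since the
skein relations preserve homology modulo $2$. We define
\[
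P_L=\sum_t2^t\,p_t .
\]
We have $\ev(z^t)=2^t$, while $\ev(K)$ is a multiple of the bracelet of
$\sum_i|m_i|c_i$. This proves (ii). For (i) we have to show that
$Z_r(z^t)/d_r\to2^t$ and $Z_r(K)/d_r\to0$.

The number $Z_r(z^t)$ is the dimension of the space for $\Sigma$ with $t$
points of colour $1$. Place these points side by side next to one cuff. The
colour of that cuff then changes by $\pm1$ at each of them, in $2^t$ possible
ways, and the total change is even. For each of these ways the admissible
colourings of the $3g-3$ cuffs are the same as without the points, except
within a bounded distance from the hyperplanes on which an admissibility
inequality is an equality. There are $O(r^{3g-4})$ such exceptions, and the
first limit follows.

To evaluate $Z_r(K)$ choose a pants decomposition containing the $c_i$, and
cut $\Sigma\times S^1$ along the tori $c_i\times S^1$. The complement of these
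tori contributes the dimension of the space of the cut surface, and the tori
contribute the matrices \eqref{torus}. Up to an error $O(r^{3g-4})$ from
colours near $0$ or $r$, we obtain a bounded number of sums
\[
\sum_{a\in\Pi}A^{2\sum_i\pm m_ia_i},
\]
with coefficients of modulus one. Each $\Pi\subset\BZ^{3g-3}$ is the set of
colourings which are admissible after certain bounded shifts. It is defined by
parity conditions and by linear inequalities whose linear parts do not depend
on $r$. The translation $a_1\mapsto a_1+2$ therefore changes $\Pi$ by only
$O(r^{3g-4})$ points, while it multiplies each term by $A^{\pm4m_1}$. Since
$u^{4m_1}\neq1$, each sum is $O(r^{3g-4})$.
\end{proof}

\section{A point moving through a pants decomposition}\label{network}

In this section $A=e^{\pi i/2r}$. Let $\bar S$ be a sphere with $d+3$ marked
points, $d\geq1$, and let $\CP$ be a pants decomposition, with $d$ cuffs. The
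surface $S$ is obtained by adding one more point $x$, of colour $1$.

\subsection{Walks}

Choose a base point on each cuff. An arc in a trinion between two such base
points is \emph{essential} if it cannot be deformed into a cuff with its ends
fixed.

\begin{defn}
A mapping class $f$ of $S$ is a \emph{walk} if $x$ is the base point of a cuff
and
\[
f=\Delta\circ\alpha_s\circ\dots\circ\alpha_1,\qquad s\geq1,
\]
where
\begin{itemize}
\item[(i)] $\alpha_j$ pushes $x$ along an essential arc in a trinion $T_j$,
and these arcs form a closed path,
\item[(ii)] $T_j$ and $T_{j+1}$ lie on opposite sides of the cuff $c_j$ on
which $\alpha_j$ ends, for all $j\in\BZ/s$,
\item[(iii)] $\Delta$ is a multitwist along curves parallel to the cuffs and
disjoint from $x$.
\end{itemize}
\end{defn}

\begin{lem}\label{dichotomy}
Let $f$ be a pure mapping class of $S$ which becomes a multitwist $\delta$
along cuffs when $x$ is forgotten. Up to conjugation and inversion, one of the
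following holds.
\begin{itemize}
\item[(i)] $x$ lies in a trinion $T$, and $f$ is the product of a multitwist
along cuffs and the push along a loop in $T$.
\item[(ii)] $f$ is a walk.
\end{itemize}
\end{lem}

\begin{proof}
By the Birman exact sequence, the classes lying over $\delta$ correspond to
the lifts of $\delta$ to the universal cover of the punctured surface
$\bar S$. A change of the position of $x$ in the cover conjugates the class.
The lift corresponding to $f$ acts on the tree whose vertices are the lifted
trinions and whose edges are the lifted cuffs. It inverts no edge, since
$\delta$ preserves each trinion.

If it fixes a vertex, we place $x$ in the corresponding trinion and obtain
(i). Otherwise it translates along an axis. We then place $x$ on a lifted cuff
of this axis and join it to its image by a path which follows the axis. This
path consists of arcs between distinct boundary lines of lifted trinions,
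which are essential. Consecutive arcs lie on opposite sides of a cuff. The
same holds for the last and the first arc, since the axis is translated along
itself. This is (ii).
\end{proof}

\subsection{The eigenspaces of a walk}

\begin{propn}\label{small}
Let $f$ be a walk. There is a constant $C$ and a dense set of vectors
$\theta\in(0,1)^{d+3}$ with the following property. If the colours $k_i$ of
the marked points of $\bar S$ satisfy $k_i/r\to\theta_i$, then for large $r$
every eigenspace of $\rho_r(f)$ has dimension at most $Cr^{d-1}$.
\end{propn}

\begin{proof}
Let $V^{(j)}$ be the space in which $x$ lies on $c_j$. It has a basis of
colourings in which the two sides of $c_j$ carry colours differing by $\pm1$.
The operator $\Delta$ is diagonal in this basis.

While $x$ is inside $T_j$, every cuff has a single colour. Call a pair
$(j,b)$, with $j\in\BZ/s$ and $b\in\BZ^\CP$, a \emph{site} if the corresponding
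summand of the space is non-zero. By \S\ref{conventions}(ii), the operator
$\alpha_j:V^{(j-1)}\to V^{(j)}$ is a direct sum of blocks, one for each site
$(j,b)$. The block acts on the space of the four-holed sphere
$T_j\setminus\{x\}$, which has dimension at most two. By condition (ii) in
the definition of a walk, a basis vector of $V^{(j)}$ belongs to one site
$(j,b)$ and to one site $(j+1,b')$, where $b'$ differs from $b$ by $\pm1$ on
the cuff $c_j$ only. We regard the basis vector as an \emph{edge} from the
first site to the second, and give it the sign of this difference.

An eigenvector $\psi$ of $f$ with eigenvalue $\lambda$ determines a function on
all the edges, through $\psi,\ \alpha_1\psi,\ \alpha_2\alpha_1\psi,\dots$. At a
site with a two-dimensional block there are two incoming and two outgoing
edges, and
\begin{equation}\label{scatter}
\begin{pmatrix}\psi^{\rm out}_+\\ \psi^{\rm out}_-\end{pmatrix}
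=U\begin{pmatrix}\psi^{\rm in}_+\\ \psi^{\rm in}_-\end{pmatrix}.
\end{equation}
The matrix $U$ is the block of $\alpha_j$. For $j=s$ it is followed by the
invertible diagonal matrix $\lambda^{-1}\Delta$. Let us call the site
\emph{regular} if its block is two-dimensional and $U_{--}\neq0$.

Define the height of $(j,b)$ to be $\sum_cb_c$. In \eqref{scatter}, the edges
carrying $\psi^{\rm in}_+$ and $\psi^{\rm out}_-$ join the site to lower
sites, and the other two join it to higher sites. If the site is regular and
$\psi^{\rm in}_+=\psi^{\rm out}_-=0$, then $\psi^{\rm in}_-=0$, and hence
$\psi^{\rm out}_+=0$. Induction on the height now shows that an eigenvector
which vanishes on all edges at irregular sites is zero. The dimension of an
eigenspace is thus at most four times the number of irregular sites, which we
are going to count.

A one-dimensional block occurs only within a bounded distance from one of the
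admissibility hyperplanes of $T_j$. Since $T_j$ is bounded by at least one
cuff, there are $O(r^{d-1})$ such sites.

Now consider a two-dimensional block, and let $b_1,b_2,b_3$ be the colours
around $T_j$. The free group $\pi_1(T_j)$ acts projectively on the block by
pushing $x$. The eigenvectors of the $i$-th boundary loop are the two basis
vectors in which $x$ lies next to that boundary component. By \eqref{gauss}
the ratio of the eigenvalues is $\mu_{b_i+1}/\mu_{b_i-1}=e^{2\pi i(b_i+1)/r}$.
After lifting the action to $SL_2(\mathbb C)$, the boundary loops therefore
have the traces $\pm\xi_i$, where
\[
\xi_i=2\cos\big(\pi(b_i+1)/r\big).
\]

Let $y$ be the boundary loop at the beginning of the arc $\alpha_j$, and let
$y'$ be the boundary loop at its end, transported back along the arc. If
$U_{--}=0$, then $y$ and $y'$ have a common eigenvector, so that
$\tr[y,y']=2$. By Fricke's theorem, $\tr[y,y']-2$ is a polynomial in the three
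boundary traces. It is not the zero polynomial: the arc is essential, so $y$
and $y'$ have no common fixed point in a Fuchsian representation. Multiplying
over all choices of signs, we obtain a non-zero polynomial
$W_j(\xi_1,\xi_2,\xi_3)$ which vanishes whenever $U_{--}=0$.

Some of the $\xi_i$ belong to cuffs, and the others to marked points. For a
dense set of $\theta$, each $W_j$ remains a non-zero polynomial in the
variables of the cuffs when the other variables are sufficiently close to the
values $2\cos(\pi\theta_i)$. The map $b_i\mapsto\xi_i$ is injective. Hence
$W_j$ vanishes on at most $\deg(W_j)\,r^{d-1}$ colourings of the cuffs.
\end{proof}

\part{The conjecture of Andersen, Masbaum and Ueno}

\section{Surface groups}

Let $\Sigma$ be closed of genus $g\geq2$, with marked points $x_1,\dots,x_n$.
Fix colours $k_1,\dots,k_n$ with even sum and $k_1\geq1$. Let $\gamma$ be a
loop based at $x_1$ which avoids the other marked points. We denote by
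$\Lambda_r(\gamma)$ the largest modulus of an eigenvalue of the push along
$\gamma$, the maximum being taken over all primitive $4r$-th roots $A$. Lengths
refer to the closed surface.

\begin{thm}\label{thmA}
We have
\[
\liminf_{r\to\infty}\Lambda_r(\gamma)\;\geq\;
\exp\big(\tfrac12\,k_1\,\ell_{\min}(\gamma)\big).
\]
If $\gamma$ is not homotopic in $\Sigma$ to a power of a simple loop, the right
hand side is at least $(3+2\sqrt2)^{k_1}$, and the push along $\gamma$ has
infinite order in $\rho_r$ for all large $r$.
\end{thm}

\begin{proof}
Write $k=k_1$, and let $\Lambda\geq1$ be the lower limit, which we may assume
to be finite. Let $L_N$ be the coloured closure of the push along $\gamma^N$.
Each of its components winds once around $S^1$, so that Proposition
\ref{limit} applies. A component of colour $k_i$ is mapped by $\ev$ to the
character of the $(k_i+1)$-dimensional representation of $SL_2$, evaluated on
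its projection to $\Sigma$. Thus
\[
\ev(L_N)=\pm\big(t_{\gamma^{kN}}+t_{\gamma^{(k-2)N}}+\cdots\big)
\prod_{i>1}(k_i+1),
\]
where the sum ends with $t_{\gamma^N}$ or $1$. For the trivial braid,
Proposition \ref{limit} gives
$\dim V_r(\Sigma,k)/d_r\to\prod_i(k_i+1)$, as in its proof.

Every point $u$ of the unit circle is a limit of primitive $4r$-th roots
$A_r$ as $r\to\infty$. Since
$|Z_r(L_N)|\leq\Lambda_r(\gamma)^N\dim V_r(\Sigma,k)$, we conclude that
\[
|P_{L_N}(u)|\leq\Lambda^N\prod_i(k_i+1)
\]
whenever $u$ is not a root of unity. By continuity this also holds at $u=-1$.
Proposition \ref{limit}(ii) and Theorem \ref{thurston} then give
\[
\epsilon\big(t_{\gamma^{kN}}\big)\leq(k+1)\,\Lambda^N\qquad(N\geq0).
\]
The binomial theorem yields
\[
\epsilon\big((t_{\gamma^k})^N\big)
=\frac12\sum_{j=0}^N\binom Nj\,\epsilon\big(t_{\gamma^{k|N-2j|}}\big)
\leq(k+1)\,(\Lambda+\Lambda^{-1})^N .
\]
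By Proposition \ref{growth} it follows that
$2\cosh(k\,\ell_{\min}(\gamma)/2)\leq\Lambda+\Lambda^{-1}$, which is the first
claim. The second follows because a primitive non-simple closed geodesic has
length at least $4\log(1+\sqrt2)$ \cite[Chapter 4]{Bus}.
\end{proof}

\begin{cor}\label{corA}
Let $\Sigma_0$ be a compact oriented surface with an interior marked point $x$
of colour $2$. Suppose that $\gamma\in\pi_1(\Sigma_0,x)$ is not a power of a
simple loop. For all large $r$ there is a colouring of $\partial\Sigma_0$ for
which the push along $\gamma$ has infinite order in $\rho_r$. In particular,
Conjecture \ref{amu} holds for all point-pushing maps.
\end{cor}

\begin{proof}
The hypothesis implies $\chi(\Sigma_0)<0$. Glue a one-holed torus to each
boundary component. In the resulting closed surface $\gamma$ is still not a
power of a simple loop. By Theorem \ref{thmA} the push has, for large $r$ and
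some $A$, an eigenvalue of modulus greater than one. By
\S\ref{conventions}(ii) this eigenvalue occurs for one of the colourings of
$\partial\Sigma_0$.
\end{proof}

\section{Spheres with holes}

Let $S$ be a sphere with $n\geq4$ marked points, the last of which we place at
infinity. A pure mapping class $f$ is represented by a pure braid on $n-1$
strands. Let $l_{ij}$ be the linking numbers of this braid. A different
representative adds the same constant to all of them.

\subsection{Tame mapping classes}

For a fixed colouring $k$ the braid acts on a skein space over
$\mathbb Q(A)$. This space is a direct summand of a Temperley--Lieb module, on
which the cabled braid acts by a matrix over $\BZ[A^{\pm1}]$. The
characteristic polynomial $\chi_{f,k}(X,A)$ is therefore monic with
coefficients in $\BZ[A^{\pm1}]$, and its constant term is $\pm$ a power of
$A$. If $\sum_ik_i\leq2r-4$, it specializes to the characteristic polynomial
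of $\rho_r(f)$.

\begin{defn}
The class $f$ is \emph{tame} if, for every colouring $k$ and every $A$ on the
unit circle, all roots of $\chi_{f,k}$ lie on the unit circle.
\end{defn}

If $f$ is not tame, then for some $k$ there is a root of modulus greater than
one along an open arc of values of $A$. For all large $r$ this arc contains a
primitive $4r$-th root of unity. So Conjecture \ref{amu} holds for $f$, with a
colouring independent of $r$. Our task is to show that tame classes are
multitwists.

For $n=4$ this is the theorem of \cite{AMU}. Let us also note that forgetting
a marked point preserves tameness, since it amounts to giving that point the
colour $0$.

\begin{lem}\label{iso}
Tame braids with the same linking numbers have the same polynomials
$\chi_{f,k}$.
\end{lem}

\begin{proof}
If $f$ is tame, $\chi_{f,k}$ has Mahler measure one. By Boyd's theorem
\cite{Boy}, it is then, up to a unit, a product of cyclotomic polynomials
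evaluated at monomials in $X$ and $A$. At $A=-1$ pure braids act trivially, so
that all roots are equal to $1$ there. It follows that
$\chi_{f,k}=\prod_\nu\big(X-(-A)^{e_\nu}\big)$ with integers $e_\nu$.

Put $A=-e^h$, and expand the operator of the braid as $1+hH_f+O(h^2)$. The
$e_\nu$ are the eigenvalues of $H_f$. The map $f\mapsto H_f$ is additive, and
therefore depends only on the linking numbers.
\end{proof}

\begin{lem}\label{tree}
A tame class has the linking numbers of a multitwist.
\end{lem}

\begin{proof}
When all but four points are forgotten, $f$ becomes a power of a Dehn twist.
If one of the four points is $\infty$, this shows that two of the numbers
$l_{ij},l_{ip},l_{jp}$ are equal. If none of them is, it shows that two of the
sums $l_{ij}+l_{pq}$, $l_{ip}+l_{jq}$, $l_{iq}+l_{jp}$ are equal. The second
condition excludes the pattern
\[
l_{ij}=l_{jp}=l_{pq}\;\neq\;l_{ip}=l_{iq}=l_{jq}.
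\]
A symmetric function on pairs which satisfies the first condition and avoids
this pattern is a symbolic ultrametric. By the theorem of B\"ocker and Dress
\cite{BD}, there is a rooted tree with leaves $1,\dots,n-1$ and a function
$\omega$ on its inner vertices such that $l_{ij}$ is the value of $\omega$ at
the last common ancestor of $i$ and $j$.

Choose disjoint curves, one for each inner vertex $v$, which enclose the
leaves below $v$. Twist along the curve of $v$ with the exponent
$\omega(v)-\omega(\text{parent of }v)$, or $\omega(v)$ if $v$ is the root.
This multitwist has the linking numbers $l_{ij}$.
\end{proof}

The last ingredient concerns the Gaussians \eqref{gauss}. It is proved in
Appendix \ref{appB}.

\begin{lem}\label{quad}
Let $\mathcal Q(u)=\sum_{i=1}^dm_iu_i^2$ with integer coefficients, at most
four of which are non-zero. For every $\kappa>0$ there are an odd integer $R$
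and a residue $e$ such that $\mathcal Q(u)\equiv e\pmod R$ for a proportion at
least $\kappa/R$ of all $u\in(\BZ/R)^d$.
\end{lem}

\subsection{The main result for spheres}

\begin{thm}\label{thmB}
Let $S$ be a sphere with $n\leq8$ marked points, and let $f$ be a pure mapping
class with a pseudo-Anosov piece. There is a colouring for which $\rho_r(f)$
has infinite order for all sufficiently large $r$.
\end{thm}

\begin{proof}
We show by induction on $n$ that a tame class $f$ is a multitwist. The case
$n=4$ is known, so let $n\geq5$.

By Lemma \ref{tree} there is a multitwist $f'$ with the linking numbers of
$f$. Extend its curves to a pants decomposition $\CP'$ of $S$, and let $m_c$ be
the exponent of the twist along $c\in\CP'$. Some curve $c_0\in\CP'$ bounds a
disc containing exactly two marked points, which we call $x$ and $y$. There
remain $d=n-4\leq4$ curves in $\CP'$.

Let $\bar S$ be obtained by forgetting $x$. By induction, $f$ becomes a
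multitwist on $\bar S$. Choose a pants decomposition $\CP$ of $\bar S$ which
contains its curves, and apply Lemma \ref{dichotomy}.

Suppose that we are in case (i) of that lemma. Forget all marked points except
$x$ and one point at or behind each boundary component of $T$. What is left of
$f$ is the push along the given loop in a three-holed sphere. It is tame, and
hence a power of a Dehn twist. The loop is therefore conjugate to a power of a
boundary loop of $T$, and $f$ is a multitwist.

It remains to exclude case (ii). We may assume that $f$ is a walk, since
conjugation and inversion do not change the dimensions of eigenspaces. Choose
$\theta$ as in Proposition \ref{small}, with all $\theta_i$ between $0.9/n$ and
$1.1/n$. Give $x$ the colour $1$, and the other points colours $k_i$ such that
$k_i/r\to\theta_i$ and the sum of all colours is even. This sum is at most
$2r-4$ for large $r$. Take $A=e^{\pi i/2r}$. Then $\rho_r(f)$ is unitary, and
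thus diagonalizable. By Proposition \ref{small},
\begin{equation}\label{upper}
\text{each eigenvalue of $\rho_r(f)$ has multiplicity at most }Cr^{d-1}.
\end{equation}

Multitwists are tame. By Lemma \ref{iso}, the operators $\rho_r(f)$ and
$\rho_r(f')$ therefore have the same spectrum, and the latter is diagonal in
the basis of $\CP'$. Consider the basis vectors in which $c_0$ has the colour
$k_y+1$, and in which the other $d$ colours $a_c$ lie between $0.8\,r/n$ and$1.2\,r/n$. Each $a_c$ has a prescribed parity, and all such choices are
admissible. By \eqref{gauss} the corresponding eigenvalues are, up to a common
factor,
\[
(-A)^{\mathcal Q(a)},\qquad
\mathcal Q(a)=\sum_{c\neq c_0}m_c\,(a_c+1)^2 .
\]
Given $\kappa$, choose $R$ and $e$ as in Lemma \ref{quad}, and let $r$ be a
large multiple of $R$. As $R$ is odd, at least $\eta\,\kappa\,r^d/R$ of our
basis vectors satisfy $\mathcal Q(a)\equiv e\pmod R$, where $\eta>0$ depends
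only on $n$. Since $(-A)^{4r}=1$, their eigenvalues take at most $4r/R$ values.
One of these has multiplicity at least
\[
\tfrac14\,\eta\,\kappa\,r^{d-1}.
\]
For $\kappa>4C/\eta$ this contradicts \eqref{upper}.
\end{proof}

\subsection{Concluding remarks}

\begin{rem}\label{moreholes}
The hypothesis $n\leq8$ served only to ensure that at most four of the
exponents $m_c$, $c\neq c_0$, are non-zero. Forgetting a point does not
increase the number of curves in a multitwist. For arbitrary $n$ the same
induction therefore proves the conclusion of Theorem \ref{thmB}, unless the
linking numbers of $f$ are those of a multitwist along five or more curves.
\end{rem}

\begin{rem}
For a non-degenerate form in five or more variables, the product of local
densities which appears in Appendix \ref{appB} stays bounded. To go beyond
eight holes along these lines one would have to improve the bound in
Proposition \ref{small} to $o(r^{d-1})$.
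\end{rem}

\appendix

\section{Proof of Lemma \ref{cramer}}\label{appA}

The argument is the usual one for Cram\'er's theorem. Let first
$G=\sum_\mu g_\mu Z^\mu$ be a Laurent polynomial with positive coefficients in
the variables $Z=(Q^{1/2},E)$. Then
\[
\log G(Z)=\max_p\Big\{\sum_\mu p_\mu\log\frac{g_\mu}{p_\mu}
+\Big\langle\sum_\mu p_\mu\mu\,,\,\log Z\Big\rangle\Big\},
\]
where $p$ runs over the probability vectors. The expression in braces is
concave and continuous in $p$, and affine in $\log Z$. By the minimax theorem
we may exchange the maximum with the infimum over the convex cone where all
$Q_c\leq1$. The infimum of the second term over this cone is $0$ if the mean
$\sum p_\mu\mu$ is the exponent of a dominant monomial, real exponents being
allowed. Otherwise it is $-\infty$. Hence
\[
\log\inf_{Q\leq1}G=\max\Big\{\sum_\mu p_\mu\log\frac{g_\mu}{p_\mu}\;:\;
\sum_\mu p_\mu\mu\ \text{ is dominant}\Big\},
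\]
the maximum over the empty set being $-\infty$. The constraints define a
rational polytope, in which the rational points are dense. For a rational $p$
in this polytope and sufficiently divisible $N$, the multinomial term of $G^N$
with the multiplicities $Np_\mu$ is dominant. By Stirling's formula,
\begin{equation}\label{finitecase}
\limsup_N\Dom(G^N)^{1/N}\geq\inf_{Q\leq1}G .
\end{equation}

Now let $F_K$ be obtained from $F$ by replacing each $w_c$ with
$\sum_{j<K}Q_c^{2j}$. Then $\Dom(F^N)\geq\Dom(F_K^N)$. Given a point $(Q,E)$
with all $Q_c\leq1$, put $Q_c'=e^{-1/\sqrt K}Q_c$. The point $(Q',E)$ belongs
to $\CT$, and
\[
w_c(Q')\leq\big(1-e^{-2\sqrt K}\big)^{-1}\sum_{j<K}Q_c^{2j}.
\]
Each of the finitely many monomials in $Q^{1/2}$ and $E$ which occur in $F$
changes by a factor $e^{O(1/\sqrt K)}$. Thus
$F(Q',E)\leq(1+o(1))\,F_K(Q,E)$ as $K\to\infty$, uniformly in $(Q,E)$. The lemma
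follows by applying \eqref{finitecase} to $F_K$. \hfill$\square$

\section{Proof of Lemma \ref{quad}}\label{appB}

Variables with zero coefficient may be dropped. Adding a new variable replaces
the distribution of values modulo $R$ by a convolution, and so does not
increase its maximum. We may therefore assume that there are exactly four
variables, all with non-zero coefficients.

Let $p$ be an odd prime modulo which $m_1m_2m_3m_4$ is a non-zero square. The
form is then split over $\mathbb F_p$, and has $p^3+p^2-p$ zeros. If $R$ is a
product of distinct primes of this kind, the proportion of zeros modulo $R$ is
\[
\frac1R\prod_{p\mid R}\Big(1+\frac1p-\frac1{p^2}\Big).
\]
By Dirichlet's theorem the sum of the reciprocals of these primes diverges, so
that the product can be made larger than $\kappa$. \hfill$\square$

\end{document}
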